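\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{exem}[theo]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pn}{\mathbb{P}^2}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}

\title[Ergodicity of the Cremona action]{On the ergodicity of the Cremona action on point sets of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Coble's action of the Weyl group $W_n$ on the configurations of $n$ points of the complex projective plane, and prove that it is ergodic for every $n\geq 10$. A measurable invariant of the surfaces obtained by blowing up ten or more points is thus constant almost everywhere.

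More precisely, each subgroup of finite index of $W_{10}$ is already ergodic, whatever the number of points.
\end{abstract}
\maketitle

\section{Introduction}
The ground field is $\C$, and the words \emph{null} and \emph{almost every} (a.e.) refer to the Lebesgue measure class. For $n\geq 5$, let $P_n$ be the space of $n$-tuples $(p_1,\dots,p_n)$ of points of $\Pn$, modulo $\PGL(3,\C)$. Normalising the first four points, we identify it birationally with $(\Pn)^{n-4}$. One can permute the points, or apply to $p_4,\dots,p_n$ the quadratic transformation centred at $p_1,p_2,p_3$. These operations generate a birational action on $P_n$ of the Weyl group $W_n$ of the diagram $T_{2,3,n-3}$. It is the \emph{Cremona action} of Coble (\cite{Cob}, \cite[Chapter VI]{DO}). For $m\leq n$, the subgroup $W_m$ uses only the first $m$ points as centres, and carries the other ones along.

Two very general configurations have isomorphic blow-ups exactly when they lie in the same orbit, so this action governs the moduli of rational surfaces. For $n\leq 8$ the group is finite. For $n=9$ it preserves the $j$-invariant of the cubic through the points, and its translations define the elliptic Painlev\'e equation \cite{Sak}. In the infinite case, Hirschowitz studied the general orbits algebraically and showed that the very general blow-up has no non-trivial automorphism \cite{Hir}; Cantat and Dolgachev classified the finite orbits \cite{CD}.

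The analogous actions are ergodic for the $\mathrm{SU}(2)$-character varieties of surfaces \cite{Gol}, and for complex tori of dimension $\geq 2$ and hyperk\"ahler manifolds \cite{Ver}. The second result rests on a homogeneous period domain, which a general rational surface does not have. As far as we know, the ergodicity of the Cremona action was open for every $n\geq 10$. Our first theorem settles this question.

\begin{theo}\label{ThmMain}
Let $n\geq 5$. The action of $W_n$ on $P_n$ is ergodic (every invariant measurable set is null or has null complement) if and only if $n\geq 10$.
\end{theo}

The condition is necessary by the above. That it is sufficient is a particular case of the next statement, where the group does not grow with $n$.

\begin{theo}\label{ThmTen}
Every subgroup of finite index of $W_{10}$ acts ergodically on $P_n$, for every $n\geq 10$.
\end{theo}

\begin{coro}
Let $n\geq 10$. A measurable function on $(\Pn)^n$ that depends only on the isomorphism class of the blow-up is constant almost everywhere.
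\end{coro}

For ten points there is an invariant measure. Let $D$ be the determinant of the values of the ten cubic monomials at the points $p_i=(x_i:y_i:1)$. The form $\frac1D\bigwedge_{i}dx_i\wedge dy_i$ is $\PGL(3,\C)$-invariant, and dividing its volume by the Haar measure gives a measure $\mathrm{vol}$ on $P_{10}$.

\begin{coro}\label{CoroVol}
The $\sigma$-finite, absolutely continuous, $W_{10}$-invariant measures on $P_{10}$ are the multiples of $\mathrm{vol}$. None of them is a probability measure.
\end{coro}

The proof uses the cubics through nine of the points. By a theorem of Arnol'd \cite{Arn}, applied to this situation by Brunella \cite{Bru}, such a cubic almost always has a linear neighbourhood in the blow-up; this can fail without an arithmetic assumption \cite{FT}. Koike and Uehara introduced the largest such neighbourhood and asked whether its complement is null \cite{KU}. We need this in families, and prove it as a preliminary step (Proposition \ref{PropTube}). The method, which transports a semicontinuous property along dense orbits, comes from Verbitsky \cite{Ver}; Lequen applied it to Levi-flat hypersurfaces of K3 surfaces \cite{Leq}. We then find the invariants of one lattice of translations, and show that two such lattices have no common invariant. This strategy is modelled on the use of twists in \cite{Gol} and \cite{Can}. The difficulty here is that the invariants are transcendental, and only measurable in some directions. It is treated in Sections \ref{SecTen} and \ref{SecMore}.

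\section{Reminders}
Let $E\subset\Pn$ be a smooth cubic, with an inflexion point $o$ as origin, and let $\nu\in E$. We put
\[B=\Big\{p\in E^9\ \Big|\ \sum p_i=-\nu\Big\},\qquad \Lambda=\Big\{a\in\Z^9\ \Big|\ \sum a_i=0\Big\}.\]
Blowing up in $B\times\Pn$ the sections $p_1,\dots,p_9$, each one taken on the strict transform of $B\times E$, gives a smooth family $\X\to B$ with fibres $X_p$. Let $\E\simeq B\times E$ be the final strict transform and $\N$ its normal bundle. In each $X_p$ the curve $E$ is anticanonical, with normal bundle $N=\mathcal{O}_E(\nu-o)$. In particular the $(-2)$-curves of $X_p$ are disjoint from $E$.

We denote by $M$ the surface of all pairs $\mu=(E,\nu)$, where $E$ is the Weierstrass cubic of a point of the upper half-plane. As $\mu$ varies, the $k$-th fibre powers $\X^{(k)}$ of $\X\to B$ form a connected manifold of dimension $2k+10$. It maps to $P_{9+k}$, covering a dense Zariski open set with countable fibres. We may thus apply Fubini's theorem with $\mu$ as a parameter.

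The first lemma is classical (see \cite{DO}, \cite{Sak}).

\begin{lemm}\label{LemTrans}
There is an injective homomorphism $a\mapsto T_a$ from $\Lambda$ to $W_9$, and there are birational maps $\Phi_a$ of $\X$, such that
\[T_a(p;x_1,\dots,x_k)=(p+a\nu;\Phi_a(x_1),\dots,\Phi_a(x_k)).\]
The map $\Phi_a$ induces an isomorphism $X_p\to X_{p+a\nu}$ for every $p$, and is a local isomorphism of $\X$ at each point that lies on no $(-2)$-curve of its fibre. On $\E$ it is given by
\begin{equation}\label{EqAff}
(p,x)\mapsto\Big(p+a\nu,\ x-\sum a_ip_i-\tfrac12|a|^2\nu\Big).
\end{equation}
\end{lemm}
\begin{proof}
Let $e_0,\dots,e_9$ be the usual basis of the Picard group, $F=3e_0-\sum_{i\geq1}e_i$ and $\alpha=\sum a_ie_i$. We take for $T_a$ the translation
\[v\mapsto v+(v\cdot F)\alpha-\big(v\cdot\alpha+\tfrac12\alpha^2(v\cdot F)\big)F\]
of the affine Weyl group $W_9$. Put $c=\sum a_ip_i+\frac12|a|^2\nu$. The restrictions to $E$ of $T_a(e_0)$ and $T_a(e_i)$ have sums $3c$ and $p_i+a_i\nu+c$. Translating by $-c$ gives the formulas.

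It suffices to check the regularity for the simple reflections, letting $E$ be embedded by any line bundle of degree $3$. The reflection in $e_i-e_{i+1}$ changes the order of two blow-ups. In local coordinates where $E=\{w=0\}$, both families resolve the blow-up of the ideal $(w,(z-p_i)(z-p_{i+1}))$. They are isomorphic to it outside the $(-2)$-curves that appear for $p_i=p_{i+1}$, and on these fibres both give the minimal resolution of the same node. The reflection in $e_0-e_1-e_2-e_3$ is of the same kind: on the blow-up of $p_1,p_2$, contract the $(-1)$-curve $e_0-e_1-e_2$, and exchange its image with $p_3$.
\end{proof}

We give $\N$ a Hermitian metric whose curvature is invariant under the translations of $B\times E$; it is unique up to a constant. Since $\N=\mathcal{O}(9\{x=o\}-\sum\{x=p_i\})$ and $\sum dp_i=0$, the curvature is a non-zero multiple of
\begin{equation}\label{EqTheta}
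\theta=\sqrt{-1}\ \sum_{i=1}^9 dp_i\wedge d\bar p_i .
\end{equation}
In particular the metric is flat on each $\{p\}\times E$.

\begin{defi}
The pair $(E,\nu)$ is \emph{admissible} if the multiples of $\nu$ are dense in $E$ and if $\mathrm{dist}(k\nu,o)\geq ck^{-b}$ for some $b,c>0$ and all $k\geq1$.

A \emph{tube of radius $r$} in $X_p$ is an open holomorphic embedding into $X_p$ of $\{v\in\N_{|\{p\}\times E}\ |\ \|v\|<r\}$, that induces the identity on $E$ and on its normal bundle.
\end{defi}

Almost every pair is admissible. For such a pair, write $E=\C^*/q^{\Z}$ with $|q|<1$, and $N=(\C^*\times\C)/\langle A\rangle$ with $A(z,w)=(qz,\lambda w)$. The class of $\lambda$ in $E$ is $\pm\nu$, so that, with another $c>0$,
\begin{equation}\label{EqDio}
|q^j\lambda^k-1|\geq c\,k^{-b}\max(1,|q^j\lambda^k|)\qquad(j\in\Z,\ k\geq1).
\end{equation}
The flat norm is $\|(z,w)\|=|w||z|^{-s}$, where $|\lambda|=|q|^s$. Laurent expansion shows that the holomorphic functions on a disc bundle of $N$ are constant.

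The unit circle bundle $G=\{|w|=|z|^s\}/\langle A\rangle$ is a compact group. It acts on $N$ by multiplication, simply transitively on each hypersurface $\|v\|=r$. The subgroup $\{(e^t,e^{st})\ |\ t\in\C\}$ acts by parallel transport, and is dense in $G$ because $N$ has infinite order. Its orbits outside $E$ will be called \emph{leaves}. Since $G$ commutes with the homotheties, it acts on each $\N_{|\{p\}\times E}$.

The first two assertions of the next lemma are in \cite[\S 2]{KU}. Volumes on $X_p$ are computed with the $2$-form $\omega_p$ having a simple pole on $E$, with residue $dz/z$.

\begin{lemm}\label{LemTubes}
Let $(E,\nu)$ be admissible, and let $\iota$ be a tube in $X_p$, with image $\Omega$.

1. Any other tube in $X_p$ agrees with $\iota$ on their common domain.

2. The image of $\{r_1<\|v\|<r_2\}$ has volume $\kappa\log(r_2/r_1)$, where $\kappa>0$ depends only on $E$.

3. Let $R\neq E$ be an irreducible curve meeting $\Omega$. On $R\cap\Omega\setminus E$, the function $\log\|\iota^{-1}\|$ is harmonic and nowhere locally constant. The curve $R$ meets $E$ and is not contained in $\Omega$.
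\end{lemm}
\begin{proof}
Near $E$, two tubes differ by a map $(z,w)\mapsto(ze^{h_1},we^{h_2})$, where $h_1,h_2$ are holomorphic functions on a disc bundle that vanish on $E$. They are therefore zero. Similarly, the ratio of $\iota^*\omega_p$ to $\frac{dw}{w}\wedge\frac{dz}{z}$ is constant, which gives Assertion~2.

The function $\log\|v\|$ is pluriharmonic outside $E$. If it were constant on an open subset of $R$, this subset would lie in a leaf. Then $R$ would contain the whole leaf, which is dense in a real hypersurface; this is absurd. Hence $\|\iota^{-1}\|$ has no positive local extremum on $R\cap\Omega$. Its infimum is attained, since closed disc bundles are compact, and is thus $0$. Its supremum would be attained if $R\subset\Omega$.
\end{proof}

Suppose now instead that $\nu$ has finite order $m\geq2$. Then $X_p$ is a Halphen surface: the system $|-mK|$ defines an elliptic fibration $f:X_p\to\mathbb{P}^1$, whose only multiple fibre is $mE$. All fibres are irreducible if there is no $(-2)$-curve \cite[\S 2]{CD}. This holds for very general $p\in B$, because a class of $K^\perp$ that is not a multiple of $K$ has a restriction to $E$ that varies with $p$.

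We will use Manin's theorem in the following form (\cite{Man}, see \cite[\S 1.3]{ACZ}): a section of a non-isotrivial elliptic surface, whose real coordinates in a basis of periods are locally constant, is a torsion section.

\begin{lemm}\label{LemTwist}
Assume that $\nu$ has order $m\geq2$, that $X_p$ has no $(-2)$-curve and that $E$ has no complex multiplication. Let $a\in m\Lambda$ be non-zero, so that $\Phi_a$ is an automorphism of $X_p$. A measurable function on $(X_p)^k$, invariant under the diagonal action of $\Phi_a$, is a.e.\ a function of $f(x_1),\dots,f(x_k)$.
\end{lemm}
\begin{proof}
The Euler number being $12$, there is a nodal or a cuspidal fibre, so the $j$-function of $f$ takes the value $\infty$ or $0$. At the multiple fibre its value is that of a curve isogenous to $E$. Thus $j$ is not constant. As $\Phi_a$ has infinite order, one of its powers is the translation by a non-torsion section of the Jacobian fibration.

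Write this section locally as $\beta_1+\beta_2\varpi$, where $1,\varpi$ are periods and the $\beta_i$ are real analytic. Suppose that a non-trivial integral combination of $\beta_1,\beta_2$ is constant. Changing the basis, we may assume that it is $\beta_2$. Then $\beta_1$ is real and holomorphic, hence constant, against Manin's theorem. Consequently, for a.e.\ $(t_1,\dots,t_k)\in(\mathbb{P}^1)^k$, the numbers $1$ and $\beta_i(t_l)$ are linearly independent over $\mathbb{Q}$. The translation is then ergodic on the product of the $k$ fibres.
\end{proof}

\section{An example}
Until the end of Section \ref{SecInv}, we fix an admissible pair $(E,\nu)$. The following surface is the rational analogue of a Kummer surface.

\begin{exem}
Let $Y$ be the ruled surface obtained by adding a section at infinity to $N$. The map $(z,w)\mapsto(z^{-1},w^{-1})$ induces an involution of $Y$, which inverts the norm and exchanges the two sections. Its fixed points are the eight points of order at most $2$ of $G$. We denote by $X$ the minimal resolution of the quotient.
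\end{exem}

\begin{prop}\label{PropKummer}
The surface $X$ is isomorphic to $X_{p^0}$ for some $p^0\in B$, and $X_{p^0}$ has a tube whose image has null complement.
\end{prop}
\begin{proof}
The unit disc bundle of $N$ embeds into $X$ with null complement. The form $\frac{dw}{w}\wedge\frac{dz}{z}$ is invariant, so $K_X=-E$. The form $dz/z$ is not, so $X$ has no holomorphic $1$-form. By Castelnuovo's criterion $X$ is rational, with $K_X^2=0$.

Since $-K_X$ is nef, a minimal model of $X$ is $\Pn$, $\mathbb{F}_0$ or $\mathbb{F}_2$, and in the last case no point of the negative section is blown up. Hence $X$ dominates $\Pn$. Each contracted $(-1)$-curve meets the anticanonical curve once, so we blow up nine points of a smooth cubic. Line bundles of degree $3$ on $E$ are translates of $\mathcal{O}(3o)$, and $N$ is invariant under translations; therefore $X\simeq X_{p^0}$ with $p^0\in B$. Composing the embedding with an element of $G$ and a homothety gives the tube.
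\end{proof}

\section{The tubes have full measure}
The aim of this section is to extend Proposition \ref{PropKummer} to the whole family.

\begin{prop}\label{PropTube}
After scaling the metric of $\N$, there is an open holomorphic embedding $\iota:\{v\in\N\ |\ \|v\|<1\}\to\X$ over $B$, which is in each $X_p$ a tube whose image has null complement.
\end{prop}

We first need Arnol'd's linearisation, with an arbitrarily small loss of radius. The proof is the usual Newton scheme. Put $\xi=\log|z|$, $\eta=\log\|(z,w)\|\in[-\infty,\infty)$ and $\ell=-\log|q|$, fix $\eta_0\in\mathbb{R}$, and let
\[\Delta_\delta=\{|\xi|<\delta,\ \eta<\eta_0+\delta\},\qquad \Pi_\delta=\{-\ell-\delta<\xi<\delta,\ \eta<\eta_0+\delta\}.\]
Thus $\Pi_\delta$ contains $\Delta_\delta$ and $A(\Delta_\delta)$. Let $\mathcal{H}(V)$ be the space of bounded holomorphic maps $h:V\to\C^2$ that vanish on $w=0$, with the supremum norm. We write $e^h$ for the map $(z,w)\mapsto(ze^{h_1},we^{h_2})$.

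\begin{lemm}\label{LemKAM}
Let $0<\delta_0<1$. To each small enough $f\in\mathcal{H}(\Delta_{2\delta_0})$ one can associate $h\in\mathcal{H}(\Pi_{\delta_0})$, depending holomorphically on $f$ and zero for $f=0$, such that $A\circ e^f\circ e^h=e^h\circ A$ on $\Delta_{\delta_0}$.
\end{lemm}
\begin{proof}
Let $\delta_0\leq\delta-4t<\delta\leq2\delta_0$, and let $f=\sum_{j\in\Z,\,k\geq1}f_{jk}z^jw^k\in\mathcal{H}(\Delta_\delta)$. The equation $h\circ A-h=f$ is solved by $h_{jk}=f_{jk}/(q^j\lambda^k-1)$. As $|z^jw^k|=e^{(j+sk)\xi+k\eta}$, Cauchy's inequalities give
\[|f_{jk}|\sup_{\Pi_{\delta-t}}|z^jw^k|\leq |f|\,e^{-t(|j+sk|+k)}\max(1,|q^j\lambda^k|).\]
By (\ref{EqDio}), we obtain $h\in\mathcal{H}(\Pi_{\delta-t})$ and $|h|\leq Ct^{-b-2}|f|$. The relation $A\circ e^f\circ e^h=e^h\circ A\circ e^{f'}$ holds as soon as
\[f'=(f\circ e^h-f)+(h\circ A-h\circ A\circ e^{f'}).\]
After shrinking a domain by $t$, the operators $z\partial_z$ and $w\partial_w$ have norm at most $C/t$. So if $t^{-b-3}|f|$ is small, the right side is a contraction in $f'$, on a ball of $\mathcal{H}(\Delta_{\delta-4t})$ whose radius is a small multiple of $t$. Its fixed point satisfies $|f'|\leq Ct^{-b-3}|f|^2$.

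We iterate from $\delta=2\delta_0$, with $t_i=2^{-i-3}\delta_0$ for $i\geq0$. If $|f|$ is small, the successive errors $f_i$ and corrections $h_i$ tend to zero faster than any exponential. In logarithmic coordinates, the Lipschitz constants $1+C|h_i|/t_i$ of the maps $e^{h_i}$ have a convergent product. Hence $e^{h_0}\circ\dots\circ e^{h_i}$ converges on $\Pi_{\delta_0}$, uniformly in $f$, to the required map.
\end{proof}

\begin{lemm}\label{LemPersist}
If $X_{p^0}$ has a tube of radius $r_0$ and $r<r_0$, then the surfaces $X_p$ with $p$ near $p^0$ have tubes of radius $r$, which depend holomorphically on $p$.
\end{lemm}
\begin{proof}
Over a small ball $B'$ around $p^0$, identify $\N$ holomorphically with $B'\times N$, isometrically at $p^0$. Choose $\eta_0$ and $\delta_0<\min(1,\ell/2)$ such that $r<e^{\eta_0}$ and $e^{\eta_0+4\delta_0}<r_0$.

Let $\Omega$ be the image of the given tube. A differentiable trivialisation of $(\X,\E)$ identifies $B'\times\Omega$ with an open subset of $\X$. This subset has an infinite cyclic covering whose central fibre is the Stein domain $\{\eta<\log r_0\}$ of $\C^*\times\C$. A closed Stein submanifold has a Stein neighbourhood \cite{Siu}. On it, we lift the coordinate vector fields of $B'$ to holomorphic vector fields that are tangent to $\E$ and induce the constant vector fields on $\N=B'\times N$. Such lifts exist locally, and two of them differ by a section of the coherent sheaf generated by $w\partial_z$ and $w^2\partial_w$. They exist globally by Cartan's Theorem B.

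Composing their flows, we get local biholomorphisms $\varphi_p:\Pi_{3\delta_0}\to X_p$, holomorphic in $p$ near $p^0$. They induce the natural maps on $w=0$ and on its normal bundle, and $\varphi_{p^0}\circ A=\varphi_{p^0}$. There is thus a unique map $F_p:\Delta_{2\delta_0}\to\Pi_{3\delta_0}$ close to $A$ with $\varphi_p\circ F_p=\varphi_p$. It has the form $A\circ e^{f_p}$, with $f_p\in\mathcal{H}(\Delta_{2\delta_0})$ and $f_{p^0}=0$.

Let $h_p$ be given by Lemma \ref{LemKAM}. The map $\varphi_p\circ e^{h_p}$ takes the same value at $\zeta$ and $A(\zeta)$ for $\zeta\in\Delta_{\delta_0}$, so it descends to the disc bundle of radius $e^{\eta_0+\delta_0}$. It is an embedding for $p=p^0$. For $p$ near $p^0$ it is therefore an embedding on the disc bundle of radius $e^{\eta_0}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropTube}]
Let $\rho(p)$ be the supremum of the radii of the tubes in $X_p$. Let $p^0$ be given by Proposition \ref{PropKummer}. Every orbit $p+\Lambda\nu$ is dense in $B$, so $\rho>0$ everywhere by Lemmas \ref{LemTrans} and \ref{LemPersist}. The complement of a neighbourhood of $E$ has finite volume. By Lemma \ref{LemTubes}, $\rho(p)$ is thus finite, and there is a tube of radius $\rho(p)$. Let $V(p)$ be the volume of the complement of its image; we have $V(p^0)=0$.

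The map $\Phi_a$ induces an automorphism $D_a$ of $\N$ over (\ref{EqAff}). It preserves the curvature, so it multiplies the norm by a constant $c_a$. Hence
\[\rho(p+a\nu)=c_a\rho(p),\qquad V(p+a\nu)=V(p).\]

Lemma \ref{LemPersist} gives $\liminf_{p\to p^0}\rho(p)\geq\rho(p^0)$. For $r<\rho(p^0)$, it also shows that the volume of the complement of the tube of radius $r$ is continuous at $p^0$. This volume is $V(p)+\kappa\log(\rho(p)/r)$. Since $V\geq0$, both $V$ and $\rho$ are continuous at $p^0$.

By density of the orbits, $V=0$. Finitely many translates of a neighbourhood of $p^0$ cover $B$, so $\rho$ lies between two positive constants. This forces $c_a=1$. Then $\rho$ is constant, and we scale the metric so that $\rho=1$.

It remains to see that the maximal tubes form a holomorphic map $\iota$. Let $p\in B$ and $r<1$. Choose $a$ such that $p+a\nu$ lies in the neighbourhood given by Lemma \ref{LemPersist}. We have $\iota=\Phi_a^{-1}\circ\iota\circ D_a$, and tubes avoid the $(-2)$-curves by Lemma \ref{LemTubes}. By Lemma \ref{LemTrans}, $\iota$ is holomorphic on $\{\|v\|<r\}$ over a neighbourhood of $p$.
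\end{proof}

We define $g=-\log\|\iota^{-1}\|$ on the image of $\iota$, and $g=0$ elsewhere. The function $g:\X\to[0,\infty]$ is continuous, and positive almost everywhere. Where $0<g<\infty$ it is real analytic, and $\sqrt{-1}\,\partial\bar\partial g$ is a non-zero constant multiple of $\theta$.

Note that $g(x)>c$ holds exactly when some tube, of some radius $r$, sends a vector of norm $<e^{-c}r$ to $x$. This is the projection of a Borel condition on the parameters and the embedding. So $g$ is universally measurable in all the variables, including $(E,\nu)$, which justifies our uses of Fubini's theorem.

\section{The invariants of the translations}\label{SecInv}
Through $\iota$, the group $G$ acts on an open subset of full measure of each $X_p$. The next proof is an instance of Mautner's argument \cite{Mau}.

\begin{prop}\label{PropInv}
Let $d,k\geq1$, and let $u$ be a bounded measurable function on $\X^{(k)}$, invariant under $T_a$ for all $a\in d\Lambda$. Then $u$ is invariant under the diagonal action of $G$. If $k=1$, it is a.e.\ a function of $g$.
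\end{prop}
\begin{proof}
Up to a null set, $\X^{(k)}$ is the union of the compact manifolds
\[L=\{(p;v_1,\dots,v_k)\ |\ \|v_l\|=r_l\},\qquad 0<r_l<1,\]
and it suffices to work on one of them. It is a torus bundle over $B\times E^k$, with a connection induced by the Chern connection of $\N$, and with a natural volume. The element $T_a$ acts by $D_a$, which preserves both.

For $y\in\C^9$ with $\sum y_i=0$ and $t\in\C$, let $\Theta(y,t)$ be the time-one map of the horizontal lift of the constant vector field $(y;t,\dots,t)$. It preserves the volume, so $u\circ\Theta(y,t)\in L^2(L)$ depends continuously on $(y,t)$. By (\ref{EqAff}),
\[T_a\circ\Theta(y,t)\circ T_a^{-1}=\Theta\big(y,\ t-\textstyle\sum a_iy_i\big).\]
Given $t$, choose $a\in d\Lambda$ and $y$ with $\sum a_iy_i=-t$. Invariance under $T_{ma}$ yields
\[\|u\circ\Theta(y/m,t)-u\|_{2}=\|u\circ\Theta(y/m,0)-u\|_{2}.\]
Letting $m\to\infty$, we find $u\circ\Theta(0,t)=u$. But $\Theta(0,t)$ is the action of $(e^t,e^{st})$, and these elements are dense in $G$.

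If $k=1$, then $L/G=B$. The translations by $d\Lambda\nu$ are dense, hence ergodic on $B$, and $u$ is constant on $L$.
\end{proof}

From now on, $\Gamma\subset W_{10}$ is a subgroup of finite index $d$, which we may assume normal. It contains the $T_a$ with $a\in d\Lambda$. It also contains their conjugates $T'_a$ by the transposition of $p_9$ and $p_{10}$, which are the translations attached to $p_1,\dots,p_8,p_{10}$.

\section{The action on ten points is ergodic}\label{SecTen}
We prove here Theorem \ref{ThmTen} for $n=10$. Let $u$ be a bounded measurable $\Gamma$-invariant function on $P_{10}$.

For $\mu=(E,\nu)$ and $\mu'=(E',\nu')$ in $M$, consider the tuples $(\gamma;p_0,\dots,p_8)$, where $\gamma\in\PGL(3,\C)$ and where $E$ and $\gamma E'$ meet transversally at the nine points $p_0,\dots,p_8$. Put
\[p_9=p_0-\nu\in E,\qquad p_{10}=p_0-\nu'\in\gamma E',\]
each difference being computed in the corresponding cubic. Let $Z=Z_{\mu,\mu'}$ be the set of tuples such that $p_9,p_{10}\notin\{p_0,\dots,p_8\}$. It is a manifold of dimension $8$, with $\gamma$ as a local coordinate. The pair attached to $p_1,\dots,p_9$ is $\mu$, and the one attached to $p_1,\dots,p_8,p_{10}$ is $\mu'$. The union $\mathcal{Z}$ of the $Z_{\mu,\mu'}$ has dimension $12$. It maps to $P_{10}$ with countable fibres, and covers a dense Zariski open set. We view $u$ as a function on $\mathcal{Z}$.

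If $\mu$ is admissible, the value of $g$ at $p_{10}$ is a continuous function $g:Z\to[0,\infty)$. Exchanging the roles of $p_9$ and $p_{10}$, we get a function $g'$. Proposition \ref{PropInv} gives measurable functions $U_\mu$ and $U'_{\mu'}$ on $(0,\infty)$ with the following property: for a.e.\ $(\mu,\mu')$, both pairs are admissible and
\begin{equation}\label{EqReg}
g>0,\quad g'>0,\quad u=U_\mu(g)=U'_{\mu'}(g')\qquad\mbox{a.e.\ on }Z_{\mu,\mu'}.
\end{equation}
Such a couple $(\mu,\mu')$ will be called \emph{regular}.

Let $\theta,\theta'$ be the two forms (\ref{EqTheta}), pulled back to $Z$. Up to non-zero constants, they are the Levi forms of $g$ and $g'$ where these are positive. We say that a point of $Z$ is \emph{non-degenerate} if $\alpha\theta+\alpha'\theta'$ has rank at least $3$ there, for all $(\alpha,\alpha')\in\C^2\setminus\{0\}$.

\begin{lemm}\label{LemRank}
Non-degeneracy depends only on the two cubics $E$ and $\gamma E'$. It holds outside a proper closed real analytic subset of the space of transversal pairs of cubics.
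\end{lemm}
\begin{proof}
Let $F,F'$ be affine equations of the cubics, and write $dF\wedge dF'=J\,dx\wedge dy$. Move the second cubic by a projective vector field $\xi$. The velocity $V$ of an intersection point satisfies $dF(V)=0$ and $dF'(V-\xi)=0$. Measured with the residue forms, the velocities along the two cubics are thus $dF'(\xi)/J$ and $dF(\xi)/J$. Since $p_9$ and $p_{10}$ move like $p_0$, we have up to positive factors
\[\theta(\xi)=\sum_{i=0}^8\Big|\frac{dF'(\xi)}{J}(p_i)\Big|^2,\qquad \theta'(\xi)=\sum_{i=0}^8\Big|\frac{dF(\xi)}{J}(p_i)\Big|^2.\]
These forms are real analytic on the connected space of all transversal pairs, singular cubics included. By elimination of $(\alpha:\alpha')$, the degenerate pairs form a real analytic subset. It remains to find one pair outside of it.

Take $F=x^3-1$, $F'=y^3-1$, and $\xi=\xi_1\partial_x+\xi_2\partial_y$ with
\[\xi_1=a_0+a_1x+a_2y+c_1x^2+c_2xy,\qquad \xi_2=b_0+b_1x+b_2y+c_1xy+c_2y^2.\]
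The monomials are distinct characters of the group of the nine intersection points. Hence $\theta$ and $\theta'$ are proportional to $|b|^2+|c|^2$ and $|a|^2+|c|^2$. Every non-trivial combination has rank at least $5$.
\end{proof}

In the next lemma, $g'$ is allowed to vanish on the ball.

\begin{lemm}\label{LemBall}
Let $(\mu,\mu')$ be regular, and let $O\subset Z$ be an open ball of non-degenerate points on which $g>0$. Then $U_\mu$ is a.e.\ constant on the interval $g(O)$.
\end{lemm}
\begin{proof}
We begin with an observation. Let $\Sigma$ be a smooth real hypersurface of $O\cap\{g'>0\}$. If a non-trivial real combination of $g$ and $g'$ is constant on $\Sigma$, it has no critical point on $\Sigma$. Indeed, at such a point its Hessian would vanish on the tangent space of $\Sigma$. Its Levi form would vanish on a complex hyperplane, and so have rank at most $2$. If $g$ and $g'$ were both constant on $\Sigma$, some combination would be critical at a given point of $\Sigma$. Therefore
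\begin{equation}\label{EqStar}
\mbox{$g$ and $g'$ are not both constant on $\Sigma$.}
\end{equation}

Let $S$ be the closed set of the $c>0$ near which $U_\mu$ is not a.e.\ constant, and define $S'$ in the same way from $U'_{\mu'}$. By (\ref{EqStar}), the points where $g'>0$ and $dg\wedge dg'\neq0$ are dense in $O$. At such a point, (\ref{EqReg}) shows that the value of $g$ is not in $S$. Thus $S\cap g(O)$ contains no interval.

Suppose that some $c\in S'$ is interior to the interval $g'(O)$. The real analytic set $\{g'=c\}$ separates $O$, so it contains a connected smooth hypersurface $\Sigma$. By the observation, $dg'\neq0$ on $\Sigma$. If $g(z)\notin S$ for some $z\in\Sigma$, then $u$ is a.e.\ constant near $z$, and so $c\notin S'$. Hence $g(\Sigma)$ is a connected subset of $S\cap g(O)$, that is, a point. This contradicts (\ref{EqStar}).

So $U'_{\mu'}$ is a.e.\ constant on $g'(O)$. As $g'$ is a submersion almost everywhere, $u$ is a.e.\ constant on $O$. The lemma follows, since almost every value of $g$ is regular.
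\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTen} for $n=10$]
Almost every $\mu$ has the following properties: $(\mu,\mu')$ is regular for a.e.\ $\mu'$, and some $Z_{\mu,\mu'}$ has a non-degenerate point. Fix such a $\mu$ and such a point. This gives $p\in B$, and a pencil of cubics through $p_0,\dots,p_8$. By Lemma \ref{LemRank}, all members of the pencil outside a nowhere dense set are smooth and form a non-degenerate pair with $E$.

Let $c>0$. A leaf of $\{g=c\}\subset X_p$ is contained in no curve, so the parameter of the pencil is a non-constant meromorphic function on it. The leaf has therefore a point $p_{10}$, outside the exceptional curves, on one of the above members. We obtain a pair $\mu'$ and a non-degenerate point $z\in Z_{\mu,\mu'}$ with $g(z)=c$.

Let $O$ be a small ball around $z$. As $\theta\neq0$, there is $z_1\in O$ with $g(z_1)\neq c$, say $g(z_1)<c$; the other case is symmetric. Changing $\nu'$ moves $p_{10}$ along its cubic, on which $g$ is an open map by Lemma \ref{LemTubes}. After a small change we have thus $g(z_1)<c<g(z)$. These inequalities, and the conditions on $O$ in Lemma \ref{LemBall}, are stable under small changes of $\mu'$, the balls being identified by means of $\gamma$. We may then assume that $(\mu,\mu')$ is regular, and conclude that $U_\mu$ is a.e.\ constant near $c$.

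Since $c$ is arbitrary, $U_\mu$ is a.e.\ constant, so $u$ is a function of $\mu$ on $\mathcal{Z}$. By symmetry it is also a function of $\mu'$. As $Z_{\mu,\mu'}$ is non-empty for a.e.\ $(\mu,\mu')$, the function $u$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroVol}]
The measure $\mathrm{vol}$ is invariant under permutations. Put $p_1,p_2,p_3$ at the coordinate points. Then it is the quotient, by the diagonal torus, of the volume of $\frac{1}{D'}\bigwedge_{i\geq4}\frac{dx_i\wedge dy_i}{x_iy_i}$, where $D'$ is the determinant of the values of $1,x^{\pm1},y^{\pm1},(x/y)^{\pm1}$. The quadratic map $(x,y)\mapsto(1/x,1/y)$ preserves this form up to sign. The mass is infinite because of the pole along $D=0$. The density of any other invariant measure is an invariant function, hence a constant.
\end{proof}

\section{The other points}\label{SecMore}
Let $n=10+k$ with $k\geq1$, and let $u$ be a bounded measurable $\Gamma$-invariant function on $P_n$. We write $\mathbf{p}=(p_1,\dots,p_8)$ and $x=(x_1,\dots,x_k)=(p_{11},\dots,p_n)$. By Section~\ref{SecTen}, it suffices to show that $u$ does not depend on $x$.

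For a.e.\ $(\mathbf{p},p_9)$, the blow-up $X$ of these nine points contains the cubic $E$ and the image $\Omega$ of its maximal tube. By Proposition \ref{PropInv}, the function $u(\mathbf{p},p_9,\cdot,\cdot)$ agrees a.e.\ with a function on $(\Omega\setminus E)\times\Omega^k$ of the form
\begin{equation}\label{EqTilde}
\tilde u(y,x)=\psi\big(g(y),\tau_y^{-1}x\big).
\end{equation}
Here $y$ stands for $p_{10}$, the element $\tau_y\in G$ is its angular coordinate, and $\psi$ is bounded and Borel.

For $m=2,3$, let $H_m$ be the hypersurface of the $(\mathbf{p},y)$ that lie on a smooth cubic with $\nu'$ of order $m$. For general $\mathbf{p}$, the closure of its fibre is a curve $C_m$, that we view in $X$. For general $y\in C_m$, let $f_y$ be the rational function that defines the Halphen pencil of $(\mathbf{p},y)$. Although $H_m$ is null, formula (\ref{EqTilde}) allows us to restrict $u$ to it.

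\begin{lemm}\label{LemTrace}
For a.e.\ $(\mathbf{p},p_9)$ and a.e.\ $y\in C_m\cap\Omega$, the function $\tilde u(y,\cdot)$ is a.e.\ a function of $f_y(x_1),\dots,f_y(x_k)$.
\end{lemm}
\begin{proof}
Near a general point of $H_m$ we use coordinates $(\mathbf{p},\sigma,t)$. Here $\sigma$ is the parameter of the cubic through $y$ in the pencil defined by $\mathbf{p}$, and $t$ is a local function on $M$ that measures the difference between $\nu'$ and the nearby point of order $m$. Thus $H_m=\{t=0\}$, and $y=y(\sigma,t)$ for fixed $\mathbf{p}$. Let $u_\varepsilon(\mathbf{p},\sigma,p_9,x)$ be the mean of $u$ over $|t|<\varepsilon$. Let $u_0$ be a weak-$*$ limit of $u_\varepsilon$ in $L^\infty$, along a sequence $\varepsilon\to0$.

Take a non-zero $a\in dm\Lambda$. The map $T'_a$ preserves $t$, and is biholomorphic near almost every point of $\{t=0\}$. On this hypersurface it fixes $(\mathbf{p},\sigma)$, and acts on $(p_9,x)$ by the automorphism of Lemma \ref{LemTwist}. Let $\chi$ be a smooth density in the variables $(\mathbf{p},\sigma,p_9,x)$, supported near such a point, and let $\chi_t$ be its image by the restriction of $T'_a$ to the level $t$. On almost every level we have $\int u\chi=\int u\chi_t$, and $\chi_t\to\chi_0$ in $L^1$. Averaging gives $\int u_0\chi=\int u_0\chi_0$, so $u_0$ is invariant. The hypotheses of Lemma \ref{LemTwist} hold a.e.\ on $H_m$. Hence $u_0$ depends on $x$ only through the $f_y(x_l)$.

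Fix now $(\mathbf{p},p_9)$. By Lemma \ref{LemTubes}, the restriction of $g$ to $C_m\cap\Omega$ is a submersion outside a discrete set. Away from this set, the maps
\[(\sigma,x)\mapsto\big(g(y(\sigma,t)),\ \tau_{y(\sigma,t)}^{-1}x\big)\]
are submersions for small $t$, and depend smoothly on $t$. Their composition with $\psi$ is therefore continuous in $t$ for the topology of $L^1_{\mathrm{loc}}$, as one sees by approximating $\psi$ with continuous functions. So $u_\varepsilon(\mathbf{p},\cdot,p_9,\cdot)$ converges in $L^1$ to $\tilde u$ on the part of $(C_m\cap\Omega)\times\Omega^k$ that lies in our chart. By dominated convergence in $(\mathbf{p},p_9)$, the functions $u_\varepsilon$ converge in $L^1$ on the measurable set where $g(y)>0$. The limit is necessarily $u_0$, so $u_0=\tilde u$ there.
\end{proof}

The foliations defined by the functions $f_y$ can be distinguished by their behaviour along $E$.

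\begin{lemm}\label{LemTang}
For a.e.\ $(\mathbf{p},p_9)$ and a.e.\ $y\in C_m$, the foliation of $X$ defined by $f_y$ has $m+1$ tangencies with $E$, counted with multiplicity.
\end{lemm}
\begin{proof}
We may assume that the Halphen surface has irreducible fibres, and that $p_9$ lies on a smooth fibre of multiplicity one. On $X$, the pencil has class $m(3e_0-e_1-\dots-e_8)$, and its only base-point is $y\notin E$. The restriction of $f_y$ to $E$ has degree $m$, so its ramification divisor has degree $2m$ by Hurwitz's formula. The only curve along which $df_y$ vanishes is the cubic through $\mathbf{p}$ and $y$, and the order is $m-1$. This cubic meets $E$ once. Local $1$-forms with isolated zeros that define the foliation have thus $2m-(m-1)$ zeros in restriction to $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTen} for $n>10$]
Fix a general $(\mathbf{p},p_9)$ that satisfies both lemmas for $m=2$ and $m=3$. Let $p_0$ be the ninth base-point of the pencil of cubics through $\mathbf{p}$. The curve $C_m$ meets $E$ at the points that differ from $p_0$ by an element of order $m$. By Lemma \ref{LemTubes}, a component of $C_m$ through such a point leaves $\Omega$. So $g$ takes on it every value of $(0,\infty)$, and is a submersion there outside a countable set. For a.e.\ $c>0$, we can thus choose $y_2\in C_2$ and $y_3\in C_3$ that satisfy both lemmas, with $g(y_2)=g(y_3)=c$.

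Let $\tau\in G$ be such that $\tau y_2=y_3$. By (\ref{EqTilde}),
\[\tilde u(y_2,x)=\tilde u(y_3,\tau x).\]
By Lemma \ref{LemTrace}, this is a.e.\ a function of the $f_{y_2}(x_l)$, and also of the $f_{y_3}(\tau x_l)$. Now $\tau$ is a biholomorphism of $\Omega$ that preserves $E$. The foliations defined by $f_{y_2}$ and $f_{y_3}\circ\tau$ have respectively $3$ and $4$ tangencies with $E$, so they are distinct. These two functions are therefore local coordinates on the complement $\Omega'$ of a proper analytic subset of $\Omega$. It follows that $\tilde u(y_2,\cdot)$ is locally a.e.\ constant on $(\Omega')^k$. This set is connected and has full measure, so $\psi(c,\cdot)$ is a.e.\ constant.

This holds for a.e.\ $c$, so $u$ does not depend on $x$. It is then a $\Gamma$-invariant function on $P_{10}$, and is constant by Section \ref{SecTen}.
\end{proof}

\end{document}
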